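# Differential operators on rings of invariants: simplicity in characteristic zero, and its failure in every positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levasseur and Stafford asked whether the ring of differential operators on the invariants of a complex reductive group is simple. We prove this under an explicit inequality on weights. The result covers all but finitely many representations of each simple group (up to trivial summands), all representations of SL₂, and the invariants of tuples of matrices. We then give one invariant ring whose differential operators form a simple ring in characteristic zero and in no positive characteristic. Its reductions are strongly F-regular but do not have finite F-representation type. This disproves a conjecture of Raedschelders, Špenko and Van den Bergh.

## 1. Introduction

Lauritzen, Raben-Pedersen and Thomsen [LRT] proved that Schubert varieties are globally F-regular. They deduced that the associated local cohomology D-modules are simple in characteristic p, although they need not be simple in characteristic zero. An older question of the same kind asks whether the ring D(R) of differential operators on a mildly singular ring R is itself simple. We show that for rings of invariants the two characteristics exchange roles.

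### Previous results

**Conjecture 1** (a question in [LS]; Conjecture 1.1 of [SVdB]). If V is a representation of a complex reductive group G, then $D(\mathbb C[V]^G)$ is simple.

Apart from smooth quotients, this was known for finite groups [Kan], tori [MVdB], the classical representations of the classical groups [LS], and certain sums of odd representations of SL₂ [VdB2]. In [RSV1] it is described as otherwise wide open. Schwarz [Sch] proved finite generation of these rings for large representations. Tikaradze [Tik] proved simplicity of certain quantum Hamiltonian reductions twisted by a very general character of G, which does not address the untwisted ring.

Smith and Van den Bergh [SVdB] proposed an approach through characteristic p. A graded ring R has *finite F-representation type* (FFRT) if the modules $F^e_*R$, $e\ge0$, have only finitely many indecomposable summands, up to isomorphism and shift. They proved that D(R) is simple if R is strongly F-regular and has FFRT. This led to the following conjecture.

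**Conjecture 2** ([RSV1], [RSV2]). For G and V as above, the reductions of $\mathbb C[V]^G$ to large characteristic have FFRT.

This holds for finite extensions of tori [SVdB] and for the Plücker ring of Gr(2,n) [RSV2]. Hashimoto and Singh [HS] found a group of order 9 over $\overline{\mathbb F_3(t)}$ whose invariants lack FFRT. That ring is not F-pure, and the example does not bear on Conjecture 2. Strongly F-regular hypersurfaces without FFRT were also known [SS], [TT].

### New results

Let T be a maximal torus of G. For a T-module M and a cocharacter χ of T, put
$$s_M(\chi)=\sum_{w}\max(\langle w,\chi\rangle,0),$$
where w runs over the weights of M with multiplicity.

**Theorem A.** Let V be a representation of a complex reductive group G, not necessarily connected, and let $R=\mathbb C[V]^G$. Suppose that
$$s_V(\chi)>s_{\mathfrak g}(\chi)\quad\text{for all }\chi\neq0. \tag{$*$}$$
Then D(R) is simple. So is the image A of $D(\mathbb C[V])^G$ in D(R).

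**Corollary B.** Conjecture 1 holds in the following cases.

1. G is simple, and the nontrivial part of V is not one of finitely many representations depending on G.
2. G = SL₂ and V is arbitrary.
3. G is semisimple and $V=\mathfrak g^{\oplus m}$ with $m\ge2$. The same holds for tuples of $n\times n$ matrices under simultaneous conjugation.
4. G is arbitrary and $V=E^{\oplus m}$, where E is any representation and m is large enough.

**Theorem C.** Let k be algebraically closed, $V_1=k^7$, $V_2=k^4$, and
$$W=V_1^{\oplus6}\oplus (V_1^*)^{\oplus8}\oplus V_2^{\oplus3}\oplus (V_2^*)^{\oplus5}\oplus\operatorname{Hom}(V_1,V_2)^{\oplus3},\qquad R_k=k[W]^{\mathrm{SL}_7\times \mathrm{SL}_4}.$$
Then $D(R_{\mathbb C})$ is simple. In every characteristic $p>0$, the ring $R_k$ is the reduction of $R_{\mathbb C}$ and is strongly F-regular, but it does not have FFRT and $D(R_k)$ is not simple.

In particular, Conjecture 2 is false. The last assertion of Theorem C uses a converse to the theorem of Smith and Van den Bergh (Proposition 3.1).

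We do not settle Conjecture 1 for all representations violating (∗). Nor do we decide whether Grassmannians or Schubert varieties have FFRT.

## 2. Characteristic zero

Put $S=\mathbb C[V]$ and $D=D(S)$. We realize A as a quotient of one isotypic component of a direct image along $G\times V\to V\times V$. This map is not proper, but (∗) forces the boundary of a compactification to contribute nothing to that component. The decomposition theorem then applies. The weight estimate is in the spirit of [VdB1] and [Tel]. Our conventions for D-modules are those of [HTT].

### 2.1. A reduction

**Lemma 2.1.** To prove Theorem A, it suffices to show that A is a semisimple $D^G$-bimodule when G is connected.

*Proof.* A nonzero ideal of A or of D(R) meets R nontrivially. Indeed, a nonzero element of least order in the ideal commutes with R, and so lies in R.

Since R is a domain, any two nonzero ideals of A therefore have nonzero product. If A is a semisimple bimodule, it follows that A is simple. Every nonzero ideal of D(R) meets A, and hence contains 1.

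Now let G be disconnected, and let $A^\circ$ be the algebra attached to $G^\circ$. As a $D^G$-bimodule, A is a subquotient of $A^\circ$. So it suffices to apply the following fact with $\Gamma=(G/G^\circ)^2$: if a finite group Γ acts on a complex algebra C, then a semisimple C-module M is semisimple over $C^\Gamma$.

To see this, note that $(C\rtimes\Gamma)\otimes_CM$ is semisimple over C, hence over $C\rtimes\Gamma$ by Maschke's argument. Applying the averaging idempotent of Γ gives a semisimple $C^\Gamma$-module isomorphic to M. ∎

From now on G is connected. Let $H=G\times G$ act on $Z=V\times V$. For a morphism $f:Y\to Z$ from a smooth variety, put
$$M^j(f)=\Gamma(Z,\mathcal H^jf_+\mathcal O_Y).$$
If f is equivariant for a closed subgroup of H, this is an equivariant $D\otimes D$-module, and in particular a rational representation of that subgroup. The transposition $x\mapsto x$, $\partial\mapsto-\partial$ on the second factor identifies $D\otimes D$-modules with D-bimodules.

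Define a character of H by $\theta(h_1,h_2)=\det_V(h_2)$. For a rational H-module M, let $M_\theta$ be its θ-eigenspace. The functor $M\mapsto M_\theta$ is exact.

### 2.2. The algebra A as a direct image

Let H act on $G\times V$ by $(h_1,h_2)(g,v)=(h_1gh_2^{-1},h_2v)$. The map
$$a:G\times V\to Z,\qquad a(g,v)=(gv,v),$$
is equivariant.

**Lemma 2.2.** The $D^G$-bimodule A is a quotient of $M^0(a)_\theta$.

*Proof.* Factor a as the closed embedding $i:G\times V\to G\times Z$ followed by the projection. Write $(v_1,v_2)$ for a point of Z. The module $K=\Gamma(G\times Z,i_+\mathcal O)$ is free of rank one over $\mathbb C[G]\otimes D$, with D acting in $v_1$. A generator is the delta function $\delta=\delta(v_2-g^{-1}v_1)$.

The coordinates of $v_2-g^{-1}v_1$ span a copy of $V^*$ on which H acts through its second factor. So δ has character θ, and
$$K_\theta=(\mathbb C[G]\otimes D)^H\delta=D^G\delta .$$
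The group G is affine and has a bi-invariant volume form. Hence $M^0(a)$ is the top relative de Rham cohomology $K/\mathfrak gK$, where $\mathfrak g$ acts by invariant vector fields on the factor G.

Regard elements of K as integral kernels: multiply by $s(v_2)\,dv_2$ and take the residue in $v_2$. Then $(f\otimes P)\delta$ is the kernel of the map
$$S\to\mathbb C[G]\otimes S,\qquad s\mapsto\big(g\mapsto f(g)\,P(g\cdot s)\big).$$
Composing with the invariant integral $\mathbb C[G]\to\mathbb C$ gives a D-bimodule map $K\to\operatorname{End}_{\mathbb C}(S)$. It kills $\mathfrak gK$ and sends $P\delta$ to $P\rho$, where $\rho:S\to R$ is the Reynolds operator. So $M^0(a)_\theta$ maps onto $D^G\rho\cong A$. ∎

### 2.3. A compactification

Choose a projective H-equivariant compactification X of G. For example, take the closure of G in $\mathbb P(\operatorname{End}(E)\oplus\mathbb C)$ for a faithful representation E. Sending g to itself and to its graphs on V and on $\mathfrak g$ gives an equivariant embedding
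$$G\to X\times\operatorname{Gr}(\dim V,V\oplus V)\times\operatorname{Gr}(\dim\mathfrak g,\mathfrak g\oplus\mathfrak g).$$
Let $\overline G$ be a projective equivariant resolution of the closure of the image, chosen to be an isomorphism over G. By the Bruhat decomposition, $\overline G$ is a spherical H-variety. It therefore has finitely many orbits.

Let $\mathcal E\subset\overline G\times Z$ be the total space of the tautological bundle pulled back from the first Grassmannian. It is smooth, and the projection $\bar a:\mathcal E\to Z$ is projective. Over G we have $\mathcal E|_G=G\times V$, and $\bar a$ restricts to a.

**Proposition 2.3.** Assume (∗). Let O be an H-orbit in $\overline G\setminus G$, and let $a_O:\mathcal E|_O\to Z$ be the projection. Then $M^j(a_O)_\theta=0$ for all j.

*Proof.* **Step 1: the geometry of O.** Every point of $\overline G$ is the limit of an element of $G(\mathbb C((t)))$. By the Cartan–Iwahori decomposition, O therefore contains a point
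$$x=\lim_{t\to0}\chi(t)$$
for some cocharacter $\chi\ne0$ of T.

Write $V=V_-\oplus V_0\oplus V_+$ according to the signs of the χ-weights, and similarly for $\mathfrak g$. Taking the limit of the graphs $\{(\chi(t)v,v)\}$ gives
$$\mathcal E_x=(V_-\oplus0)\ \oplus\ (0\oplus V_+)\ \oplus\ \{(v,v):v\in V_0\}. \tag{1}$$
The same formula describes the image of x in the second Grassmannian.

Let $P^-$ and P be the parabolic subgroups with Lie algebras $\mathfrak g_{\le0}$ and $\mathfrak g_{\ge0}$, and let $L=P^-\cap P$. Put
$$Q=P^-\times P,\qquad\gamma(t)=(\chi(t)^{-1},\chi(t)).$$
The cocharacter γ is central in $L\times L$ and has positive weights on the unipotent radical $Q_u$. We need three facts about x.

- Its stabilizer lies in Q. Indeed, it preserves the two projections $\mathfrak g_{\le0}$ and $\mathfrak g_{\ge0}$ of the limit subspace of $\mathfrak g\oplus\mathfrak g$.
- It is fixed by $Q_u$. For u in the unipotent radical of $P^-$, we have $u\chi(t)=\chi(t)\cdot\chi(t)^{-1}u\chi(t)$, and the second factor tends to 1. The argument for P is symmetric.
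- It is fixed by γ, because $\gamma(s)\cdot\chi(t)=\chi(t/s^2)$.

Thus $O=H\times^QO'$, where $O'=Qx=(L\times L)x$ is fixed pointwise by γ.

Decompose $Z=Z_-\oplus Z_0\oplus Z_+$ according to the signs of the γ-weights. By (1),
$$\mathcal E|_{O'}=Z_+\times Y_0,$$
where $Y_0\subset O'\times Z_0$ is a vector bundle over $O'$. The projection $f:\mathcal E|_{O'}\to Z$ is Q-equivariant. It is the product of the inclusion $Z_+\subset Z_+\oplus Z_-$ and a map $f_0:Y_0\to Z_0$.

**Step 2: weights.** By this product decomposition,
$$N^j:=M^j(f)=\operatorname{Sym}(Z_+^*)\otimes\operatorname{Sym}(Z_-)\otimes\det Z_-\otimes M^j(f_0).$$
The first two factors have γ-weights at most 0. The last has weight 0, since γ acts trivially on $Y_0$ and $Z_0$. The weight of $\det Z_-$ is $-s_V(\chi)-s_V(-\chi)$, and that of θ is $s_V(\chi)-s_V(-\chi)$.

The weights of $\bigwedge^i(\mathfrak h/\mathfrak q)^*$ are at most $2s_{\mathfrak g}(\chi)$. Hence all γ-weights of the Q-module
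$$N^{i,j}=\textstyle\bigwedge^i(\mathfrak h/\mathfrak q)^*\otimes N^j\otimes\theta^{-1}$$
are at most $2s_{\mathfrak g}(\chi)-2s_V(\chi)$. This is negative by (∗).

The weights of $\mathbb C[Q_u]$ are at most 0, so the Hochschild complex computing $H^*(Q_u,N^{i,j})$ has only negative weights. Therefore
$$H^*(Q,N^{i,j})=H^*(Q_u,N^{i,j})^{L\times L}=0. \tag{2}$$

**Step 3: induction from Q to H.** Factor $a_O$ as
$$H\times^Q\mathcal E|_{O'}\longrightarrow H\times^QZ\cong H/Q\times Z\longrightarrow Z.$$
Locally over H/Q, the first map is $\mathrm{id}\times f$. Its j-th direct image, viewed as a quasi-coherent sheaf on H/Q, is thus the homogeneous sheaf $\mathcal N^j$ with fibre $N^j$.

The direct image along the second map is computed by the relative de Rham complex. The resulting spectral sequences are H-equivariant, and they show that $M^*(a_O)$ has a finite filtration by subquotients of the modules
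$$H^l(H/Q,\Omega^i\otimes\mathcal N^j).$$
By Frobenius reciprocity, the θ-eigenspace of this module is $H^l(Q,N^{i,j})$. It vanishes by (2). ∎

### 2.4. Proof of Theorem A

Pass from G to $\overline G$ by adding one orbit at a time, keeping the union open. For a smooth closed subvariety of codimension c in a smooth variety, with inclusion i and complementary open inclusion j, there is a triangle
$$i_+\mathcal O[-c]\to\mathcal O\to j_+\mathcal O\to .$$
Apply this to $\mathcal E$ at each stage and push forward to Z. Proposition 2.3 gives an isomorphism of $D^G$-bimodules
$$M^0(\bar a)_\theta\cong M^0(a)_\theta.$$

The decomposition theorem [BBD], combined with the Riemann–Hilbert correspondence, says that the modules $\mathcal H^jf_+\mathcal O_Y$ are semisimple when f is a projective morphism of smooth varieties. So $M^0(\bar a)$ is a direct sum of simple $D\otimes D$-modules M. Each is H-stable, because H is connected and $\mathfrak h$ acts through $D\otimes D$.

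Each $M_\theta$ is zero or simple over $(D\otimes D)^H=D^G\otimes D^G$. Indeed, if $m,m'\in M_\theta$ and $m\ne0$, then $m'=Pm$ for some $P\in D\otimes D$, and we may replace P by its H-average.

Thus $M^0(a)_\theta$ is a semisimple $D^G$-bimodule. By Lemma 2.2, so is A, and Lemma 2.1 completes the proof. ∎

### 2.5. Proof of Corollary B

Trivial summands do not affect (∗).

(1) Fix a norm invariant under the Weyl group. The reflection representation is irreducible and nontrivial, so by compactness there is $\kappa>0$ with
$$\max_w\langle w\lambda,\chi\rangle\ge\kappa|\lambda||\chi|$$
for all λ and χ, where w runs over the Weyl group. If the irreducible summands of V have highest weights $\lambda_i$, then $s_V(\chi)\ge\kappa|\chi|\sum|\lambda_i|$. So (∗) can fail only when $\sum|\lambda_i|$ is bounded by a constant depending on G.

(2) On the coroot, $s_{\mathfrak g}=2$. So (∗) fails only when the nontrivial part of V is $0$, $\mathbb C^2$, $\mathbb C^2\oplus\mathbb C^2$ or $\operatorname{Sym}^2\mathbb C^2$. In these cases R is a polynomial ring.

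(3) Here $s_V=ms_{\mathfrak g}$, and $s_{\mathfrak g}(\chi)>0$ for $\chi\neq0$. For matrices take $G=\mathrm{PGL}_n$. The invariants of a single matrix form a polynomial ring.

(4) We use induction on $\dim E$, and may assume that E is faithful. If $s_E(\chi)>0$ for all $\chi\ne0$, the same holds for real χ, because $\{s_E=0\}$ is a rational polyhedral cone. By compactness, (∗) then holds for large m.

Otherwise some $\chi\ne0$ has only nonpositive weights on E, not all zero. The sum $\chi'$ of its $N_G(T)$-conjugates has the same property and is central in G. So $E'=E^{\chi'}$ is a proper submodule, and $\mathbb C[E^{\oplus m}]^G=\mathbb C[E'^{\oplus m}]^G$. Apply the induction hypothesis to $E'$. ∎

## 3. Positive characteristic

In this section k is algebraically closed of characteristic $p>0$, and $q=p^e$. The notation is independent of Section 2. We write $\operatorname{add}P$ for the class of direct summands of finite direct sums of copies of P.

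### 3.1. Simplicity forces FFRT

Let R be a reduced, finitely generated, positively graded k-algebra with $R_0=k$. Then FFRT is equivalent to the existence of $e_1$ such that
$$F^e_*R\in\operatorname{add}P\quad\text{for all }e,\qquad\text{where }P=\bigoplus_{e\le e_1}F^e_*R. \tag{3}$$
FFRT clearly implies (3). Conversely, the degree-zero endomorphism ring of a graded indecomposable module is local. So such a module lies in $\operatorname{add}P$ only if it is a summand of a shift of P.

**Proposition 3.1.** Suppose R is F-split. Then D(R) is simple if and only if R is strongly F-regular and has FFRT.

*Proof.* The "if" direction is [SVdB, Theorem 4.2.1]. Suppose D(R) is simple.

If I is a D(R)-stable ideal of R, then $\{\delta:\delta(R)\subset I\}$ is an ideal of D(R) containing I. So R is a simple D(R)-module. An F-split ring with this property is strongly F-regular [Smi].

Recall that $D(R)=\bigcup_q\operatorname{End}_{R^q}(R)$. Let $\epsilon\in D(R)$ be an $R^p$-linear projection of R onto $R^p$. By simplicity, $1=\sum_{i=1}^n\alpha_i\epsilon\beta_i$, where all $\alpha_i$ and $\beta_i$ are $R^q$-linear for some $q\ge p$.

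So the identity of the $R^q$-module R factors through $(R^p)^{\oplus n}$. This says that $F^e_*R\in\operatorname{add}F^{e-1}_*R$. Applying $F_*$ repeatedly gives (3). ∎

Now let $R=R_k$ be the ring of Theorem C. We will construct an additive functor that carries the modules $F^e_*R$ to modules containing, as summands, the Frobenius pushforwards of one fixed module on a family of elliptic curves. Frobenius kernels were used to study Frobenius summands in [RSV1]. The failure of FFRT for cones over elliptic curves is discussed in [SVdB]. For cohomology of group schemes we refer to [Jan].

### 3.2. Coordinates

The linearly independent 6-tuples in $V_1$ form a single SL₇-orbit, whose complement has codimension 2. The same holds for triples in $V_2$. Fixing these vectors to be standard basis vectors gives
$$R\cong B^U,\qquad B=k\big[\operatorname{Hom}(V_1,V_2)^{\oplus3}\oplus(V_1^*)^{\oplus8}\oplus(V_2^*)^{\oplus5}\big].$$
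Here $U=\mathbb G_a^6\times\mathbb G_a^3$ is the stabilizer, and $t=(t_1,t_2)$ acts on $V_i$ by $\left(\begin{smallmatrix}I&t_i\\0&1\end{smallmatrix}\right)$. We write $U_e$ for the e-th Frobenius kernel of U.

Write the three homomorphisms as $\left(\begin{smallmatrix}a_j&b_j\\c_j&y_j\end{smallmatrix}\right)$, where $a_j$ has size $3\times6$ and $y_j$ is a scalar. Write the covectors on $V_i$ as the rows of $(z_i\mid\sigma_i)$, where $z_1$ has size $8\times6$ and $z_2$ has size $5\times3$. Then U fixes c and z, and acts by
$$\begin{aligned}a_j&\mapsto a_j+t_2c_j, & b_j&\mapsto b_j+y_jt_2-a_jt_1-t_2c_jt_1,\\ y_j&\mapsto y_j-c_jt_1, & \sigma_i&\mapsto\sigma_i-z_it_i.\end{aligned} \tag{4}$$
A symbol such as $(c^q)$ denotes the ideal generated by the q-th powers of all entries of the $c_j$.

The formulas (4) respect the following two gradings, in which unlisted variables have value 0.

- *Weight:* $t,b,\sigma$ have weight 1, and c has weight −1.
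- *Degree:* $y,c$ have degree 1, and $t_2,\sigma_2$ have degree −1.

Put $\Lambda=k[a,y]$. Let φ be the $9\times9$ matrix over Λ given by
$$\varphi(t)=(y_jt_2-a_jt_1)_{j=1,2,3}.$$
Its determinant Δ is a cubic form in $y_1,y_2,y_3$.

**Lemma 3.2.** For general a, the plane cubic $\Delta(a,y)=0$ is smooth.

*Proof.* One example suffices. If $a:k^6\to k^9$ is an isomorphism onto the kernel of a surjection $(C_1,C_2,C_3):k^9\to k^3$, then Δ is a nonzero multiple of $\det\sum y_jC_j$. Take
$$\sum y_jC_j=\begin{pmatrix}\lambda y_1&y_3&y_2\\y_3&\lambda y_2&y_1\\y_2&y_1&\lambda y_3\end{pmatrix}.$$
The determinant is $(\lambda^3+2)y_1y_2y_3-\lambda(y_1^3+y_2^3+y_3^3)$. This Hesse cubic is smooth for general λ in every characteristic. ∎

### 3.3. Modules supported on the cubics

Let $\mathcal H=H^{18}_{(c)}(\Lambda[b,c])$. It is the free $\Lambda[b]$-module on the monomials with negative exponents in all 18 entries of c. Since these entries are invariant, $\mathcal H$ is a rational U-module.

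Shift the weight so that $(\prod c)^{-1}$ has weight 0. Each weight space $\mathcal H_n$ is then a finite free Λ-module, and is zero for $n<0$. The annihilator $\mathcal H[q]$ of $(c^q)$ is isomorphic to $\Lambda[b,c]/(c^q)$ as a U-module, and it contains $\mathcal H_n$ for $n<q$.

Let $M_n$ be the weight n part of $H^1(U,\mathcal H)$. For $q>n$, the Hochschild complexes of $(U,\mathcal H)$ and $(U_e,\mathcal H[q]/(b^q))$ coincide in weight n, because $t^q$ and $b^q$ have weight q. Since $U_e$ fixes q-th powers, $M_n$ is a finitely generated $\Lambda^q$-module, graded by degree. Moreover,
$$M_n\ \text{ is a }\Lambda^q\text{-direct summand of }\ H^1\big(U_e,\Lambda[b,c]/(b^q,c^q)\big)\quad\text{for all }q>n. \tag{5}$$

**Lemma 3.3.** Each $M_n$ is killed by a power of Δ. If a prime $\mathfrak p\subset\Lambda$ contains Δ, then $(M_n)_{\mathfrak p}\ne0$ for some n.

*Proof.* The group U fixes a and y modulo $(c)$. So for $f\in\Lambda$, multiplication by $f^q$ is a U-endomorphism of $\mathcal H[q]$. It follows that, for any multiplicative set $\Sigma\subset\Lambda$, the localization $\Sigma^{-1}\mathcal H$ is a rational U-module, and
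$$H^1(U,\Sigma^{-1}\mathcal H)=\bigoplus_n\Sigma^{-1}M_n .$$

Filter $\mathcal H[1/\Delta]$ by the annihilators of the powers of $(c)$. The successive quotients are direct sums of copies of $\Lambda[1/\Delta][b]$, with the action $b\mapsto b+\varphi(t)$. In the coordinates $\varphi^{-1}b$, this is the injective U-module $\Lambda[1/\Delta]\otimes k[U]$. This proves the first assertion.

Now suppose that $\Delta\in\mathfrak p$ and $H^1(U,\mathcal H_{\mathfrak p})=0$. As U is unipotent, $\mathcal H_{\mathfrak p}$ is an injective U-module, and hence an injective $U_1$-module. So it is free over the local Frobenius algebra
$$kU_1=k[\partial_1,\dots,\partial_9]/(\partial_1^p,\dots,\partial_9^p).$$

Take successively the kernels of the p-th powers of the entries of c. Each of these powers acts surjectively on the preceding kernel, so each kernel is again free over $kU_1$. Thus $\Lambda_{\mathfrak p}[b,c]/(c^p)$ is free. On this ring the $\partial_i$ act as the derivations obtained by differentiating (4).

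In a free $kU_1$-module, every invariant lies in the image of the socle element $\omega=\prod\partial_i^{p-1}$. Apply this to the invariant 1 and clear denominators. We obtain
$$f^p=\omega(g)\quad\text{in }\Lambda[b,c]/(c^p),\qquad\text{for some }g\text{ and some }f\in\Lambda\setminus\mathfrak p.$$

Choose a k-point w with $b=c=0$, $\Delta(w)=0$ and $f(w)\ne0$. Choose $0\ne\tau\in\ker\varphi(w)$. By (4), the vector field $\xi=\sum\tau_i\partial_i$ vanishes at w.

The socle of $kU_1$ lies in every nonzero ideal, so $\omega=\xi\omega'$ for some $\omega'$. Hence $f(w)^p=\xi(\omega'g)(w)=0$, a contradiction. ∎

### 3.4. Recovering these modules from $F^e_*R$

Let $Y=\operatorname{Spec}\Lambda[z]=\operatorname{Spec}B/(b,c,\sigma)$. The inclusion $R\subset B$ gives a map $Y\to\operatorname{Spec}R$.

Let $Y^\circ\subset Y$ be the open set where $z_1$ and $z_2$ have full rank. Its complement has codimension 3, so
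$$H^0(Y^\circ,\mathcal O)=\Lambda[z],\qquad H^1(Y^\circ,\mathcal O)=0. \tag{6}$$
Define an additive functor from R-modules to Λ-modules by
$$\Psi(P)=H^1(Y^\circ,P\otimes_R\mathcal O_Y)\otimes_{\Lambda[z]}\Lambda[z]/(z).$$

**Lemma 3.4.** The module $\Psi(F^e_*R)$ is finitely generated over Λ and is $\mathbb Q$-graded by degree. For $q>n$ it has $M_n$ as a direct summand, with Λ acting on $M_n$ through q-th powers.

*Proof.* Put $\bar B=B/(b^q,c^q,\sigma^q)=B\otimes_{B^q}\Lambda[z]^q$. The Hochschild complex $C^\bullet$ of $(U_e,\bar B)$ is a complex of finite free $\Lambda[z]^q$-modules. There is a natural map $R\otimes_{R^q}\Lambda[z]^q\to H^0(C^\bullet)$.

Let h be the product of the determinants of maximal square submatrices $z_1'$ of $z_1$ and $z_2'$ of $z_2$. Then $h\in R$. Let $\sigma_i'$ consist of the corresponding entries of $\sigma_i$. The functions $\tau_i=-(z_i')^{-1}\sigma_i'$ transform by $\tau_i\mapsto\tau_i+t_i$, so $B_h=R_h[\tau]$ is a polynomial ring over $R_h$.

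The monomials in τ with all exponents less than q span a copy of the regular representation $k[U_e]$. Therefore
$$B_h\cong(R\otimes_{R^q}B^q)_h\otimes_kk[U_e],\qquad \bar B_h\cong(R\otimes_{R^q}\Lambda[z]^q)_h\otimes_kk[U_e].$$

Let $\Lambda[z]$ act on $C^\bullet$ through q-th powers. The open sets $h\neq0$ cover $Y^\circ$, so $C^\bullet$ restricts on $Y^\circ$ to a resolution of $F^e_*R\otimes_R\mathcal O_Y$. By (6),
$$H^1(Y^\circ,F^e_*R\otimes_R\mathcal O_Y)=H^1(C^\bullet)=H^1(U_e,\bar B).$$
This module is finitely generated over $\Lambda[z]$ and graded by degree.

It is also nonnegatively graded by total degree in $(z,\sigma)$. The degree zero part for that grading is $H^1(U_e,\Lambda[b,c]/(b^q,c^q))$, and this part survives as a direct summand modulo $(z)$. Now apply (5). ∎

### 3.5. Slopes on an elliptic curve

Let $S\subset\operatorname{Spec}k[a]$ be the open set over which Δ defines a smooth cubic. It is nonempty by Lemma 3.2. Let $\mathcal C\subset S\times\mathbb P^2$ be the family of these cubics, and let $\mathfrak p\subset\Lambda$ be its homogeneous prime ideal.

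**Lemma 3.5.** Let N be a finitely generated $\mathbb Q$-graded Λ-module that is killed by a power of Δ and has $N_{\mathfrak p}\ne0$. Then there is no finitely generated $\mathbb Q$-graded Λ-module Q with $F^e_*N\in\operatorname{add}Q$ for all e.

*Proof.* Suppose Q exists. Replacing N by a Frobenius pushforward and Q by $Q/\Delta Q$, we may assume that Δ kills both. Split both modules according to the class of the degree in $\mathbb Q/\mathbb Z$ and shift the pieces. We may thus assume that N and Q are $\mathbb Z$-graded. Let $\mathcal N$ and $\mathcal Q$ be the associated sheaves on $\mathcal C$.

The summand $\bigoplus_iN_{j+qi}$ of $F^e_*N$ has associated sheaf $F^e_*(\mathcal N(j))$. Its identity map factors through a sum of copies of Q. Taking homogeneous components of this factorization shows that $F^e_*(\mathcal N(j))$ is a direct summand of a finite sum of twists $\mathcal Q(l)$.

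This remains true after dividing $\mathcal N$ and $\mathcal Q$ by their torsion. The resulting sheaves are locally free on the generic fibre. After shrinking S, we may therefore assume that they are vector bundles, with $\mathcal N\ne0$.

Fix a closed point $s\in S$, with fibre E, and put $r=\operatorname{rank}\mathcal Q$. By the Krull–Schmidt theorem on E, every indecomposable summand of
$$\mathcal G_{e,j}=F^e_*(\mathcal N(j))|_E$$
has rank at most r.

Filter $\mathcal N|_E$ by line bundles. Fix j so large that the line bundles in the induced filtration of $\mathcal F=\mathcal N(j)|_E$ have positive degree. Let d be the largest of these degrees.

We have $\mathcal G_{e,j}=F^e_*\big(\mathcal N(j)/\mathfrak m_s^{[q]}\mathcal N(j)\big)$. Since $\mathcal N$ is flat over S, this is an iterated extension of copies of $F^e_*\mathcal F$.

Up to an isomorphism of schemes, $F^e:E\to E$ is an isogeny with infinitesimal kernel. By flat base change along this isogeny, $F^{e*}F^e_*\mathcal F$ is an iterated extension of copies of $\mathcal F$. So $F^{e*}\mathcal G_{e,j}$ is filtered by line bundles with degrees in $[1,d]$.

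A direct summand is both a subbundle and a quotient. Hence every nonzero summand of $\mathcal G_{e,j}$ has slope in $[1/q,\,d/q]$. But a bundle of positive slope and rank at most r has slope at least $1/r$. Taking $q>rd$ gives a contradiction. ∎

### 3.6. Proof of Theorem C

**Characteristic zero.** Let χ have weights $u_i$ on $V_1$ and $v_j$ on $V_2$. The vectors and covectors alone give
$$s_W(\chi)\ge7\sum|u_i|+4\sum|v_j|.$$
On the other hand,
$$s_{\mathfrak g}(\chi)=\sum_{i<i'}|u_i-u_{i'}|+\sum_{j<j'}|v_j-v_{j'}|\le6\sum|u_i|+3\sum|v_j|.$$
So (∗) holds, and $D(R_{\mathbb C})$ is simple by Theorem A.

**F-regularity and reduction.** The coordinate ring of each summand of W has a good filtration, by the Cauchy filtration. Tensor products preserve good filtrations [Jan, II.4.21], so $k[W]$ has one.

Hashimoto [Has] proved that if a connected reductive group acts linearly on a polynomial ring with a good filtration, then the invariant ring is strongly F-regular. This applies to $R_k$.

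The good filtration also shows that the Hilbert function of $R_k$ is independent of k. The ring $R_{\mathbb Z}$ of integral invariants is saturated in $\mathbb Z[W]$, so $R_k=R_{\mathbb Z}\otimes k$.

**Failure of FFRT.** By Lemma 3.3, choose n with $(M_n)_{\mathfrak p}\ne0$, and choose a power $q_0>n$ of p. Let N be $M_n$, with Λ acting through $q_0$-th powers.

If (3) held, Lemma 3.4 would give $F^e_*N\in\operatorname{add}\Psi(P)$ for all e, with $\Psi(P)$ finitely generated and graded. This contradicts Lemma 3.5. So $R_k$ does not have FFRT.

**Failure of simplicity.** The ring $R_k$ is F-split and does not have FFRT. By Proposition 3.1, $D(R_k)$ is not simple. ∎
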